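\documentclass[a4paper]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title[Partial regularity of the fractional flow]{Partial regularity of the fractional mean curvature flow for arbitrary initial sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the level set solution of the fractional mean curvature flow of order $s\in(0,1)$, starting from any bounded Lipschitz set in $\R^{n+1}$, is smooth outside a closed set of parabolic dimension at most $n+1-s$. For an arbitrary compact initial set the same bound holds outside a zero-dimensional set of times. No genericity, non-fattening or convexity assumption is needed.
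\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of the fractional mean curvature flow beyond its first singular time. Given $n\ge1$ and $s\in(0,1)$, the flow moves sets $E_t\subset\R^{n+1}$ with outer normal velocity
\begin{equation}\label{flow}
V_t=-H^s_{E_t}\qquad\text{on }\pa E_t,
\end{equation}
where
\begin{equation}\label{FMC}
H^s_E(x):=\text{p.v.}\int_{\R^{n+1}}\frac{\chi_{E^c}(y)-\chi_E(y)}{|y-x|^{n+1+s}}\,dy .
\end{equation}

Equation \eqref{flow} is the gradient flow of the fractional perimeter, whose minimizers have a well developed regularity theory. Caffarelli-Roquejoffre-Savin \cite{CRS} showed that flat minimizers are $C^{1,\alpha}$ and used a monotonicity formula to bound the dimension of the singular set. The regular part is smooth by \cite{BFV}, and the dimension bound was improved in \cite{SV}. Cinti-Serra-Valdinoci \cite{CSeV} later obtained perimeter and flatness estimates from stability alone.

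For the evolution there are two notions of solution. The level set solution of Imbert \cite{Imb} (see also \cite{CS,CMP}) exists for all times. The classical solution, constructed by Julin-La Manna \cite{JL}, exists for a short time. It can develop singularities even in the plane \cite{CSiV}, and the level set solution can fatten \cite{CDNV}. Long time regularity is known for Lipschitz graphs \cite{CN1} and for convex sets under a volume constraint \cite{JL2}. Cameron \cite{Cam} proved that a set at bounded distance from a Lipschitz subgraph becomes one after a waiting time. We know of no published estimate for the singular set of a general solution.

For the classical mean curvature flow, partial regularity goes back to Brakke \cite{Bra}. His theorem requires unit density, which Ilmanen \cite{Ilm} obtained for generic level sets and Bamler-Kleiner \cite{BK} obtained for outermost flows in $\R^3$. The basic tool of that theory is Huisken's monotonicity formula \cite{Hui}. No such formula is available for \eqref{flow}. A classification of singularity models is not available either, and even compact convex shrinkers need not be round \cite{CN2}.

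Here we prove a partial regularity theorem that needs neither. Let $K_0\subset\R^{n+1}$ be a closed set with compact boundary, let $K_t$ be its level set flow, and let $\K=\{(x,t):x\in K_t\}$. This covers the outer flow of a compact set and, by taking complements, the inner flow of a bounded open set. We call a point of $\pa\K$ with $t>0$ \emph{regular} if, near it and after a rotation, $\K=\{x_{n+1}\le v(x',t)\}$, where $v$ and all its space derivatives are Lipschitz in $(x',t)$ and \eqref{flow} holds for almost every $t$. (We ask only for Lipschitz dependence on $t$ because the velocity feels distant singularities.) The remaining points form the relatively closed set $\Sing\K$. We write $\dim_P$ for the Hausdorff dimension in the metric $\max\{|x-y|,|t-t'|^{1/(1+s)}\}$, in which a smooth moving hypersurface has dimension $n+1+s$.

\begin{mtheorem}
Let $n\ge1$, $s\in(0,1)$, and let $K_0\subset\R^{n+1}$ be any closed set with compact boundary. There is a set $Z\subset(0,\infty)$ of Hausdorff dimension zero such that
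\[
\dim_P\big(\Sing\K\setminus(\R^{n+1}\times Z)\big)\le n+1-s .
\]
If $|\{0<\dist(\cdot,K_0)<\mu\}|=O(\mu)$ as $\mu\to0$, for instance if $K_0$ is the closure of a Lipschitz domain, then
\[
\dim_P\Sing\K\le n+1-s .
\]
For every $K_0$ and almost every $t$, the singular set at time $t$ is empty or has dimension at most $n-2s$. If $n=1$ and $s>1/2$, the singular times form a closed subset of $(0,\infty)$ of dimension at most $\frac{2-s}{1+s}<1$, and at all other times $\pa K_t$ is a finite union of disjoint smooth curves moving by \eqref{flow}.
\end{mtheorem}

The theorem applies to the given initial set, whether or not its flow fattens. A thin spherical shell disappears along a sphere, so no bound below $n$ can hold (Remark \ref{shell}). The exponent $n+1-s$ is therefore asymptotically sharp as $s\to1$. We do not know the optimal exponent for fixed $s$.

The proof has two parts. The first is an a priori estimate for smooth flows that carry a Jacobi field $\phi\ge1$ (Theorem \ref{apriori}). We integrate the equation for $\log\phi$ over the moving surface. The change of the area element brings in the classical mean curvature, with no useful sign. But $\phi$ is large wherever the surface is irregular, so truncating $\phi$ confines this term to a smooth region, where the energy dissipation controls it. Thus at scales with little dissipation the irregular set has parabolic codimension $1+s$. The other scales are counted by the energy inequality, which gives codimension $2s$.

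The second part supplies such a Jacobi field for a given flow, which need not have one. Since the kernel has a heavy tail, the distance between two nested flows grows at a rate proportional to the volume between them. If gaps of every small size were doubled in quick succession, then arbitrarily small enlargements of $K_0$ would move a fixed distance away from $K_t$, which is impossible. So near all times outside a zero-dimensional set, there are arbitrarily small gaps that are not doubled. We fill such a gap with level sets and approximate them by a smooth graph in one more dimension. The vertical component of its normal is the required Jacobi field.

Several ingredients are adapted from earlier work. The approximation by graphs is due to Evans-Spruck \cite{ES}. The two-point argument in Lemma \ref{lipschitz} follows Ishii-Lions \cite{IL}, and a global argument of this kind was used for \eqref{flow} in \cite{Cam}. Growth of the distance between nested fractional flows appears in \cite{CDNV}. The separation of nearby flows, or the associated Jacobi field, is used for the classical flow in \cite{CCMS,BK,CM}. Counting cylinders by their dissipation comes from Caffarelli-Kohn-Nirenberg \cite{CKN}, and sorting points by their good and bad scales from Cheeger-Naber \cite{ChN}.

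Section 2 collects notation and known facts. Section 3 contains an $\eps$-regularity theorem and Section 4 the a priori estimate. We approximate the level set flow by graphs in Section 5 and prove the Main Theorem in Section 6. The Schauder estimates we need are derived in the Appendix.

\section{Preliminaries}

We set $m=n+1$, $d=n+2$ and $\bar d=d+1+s$. The level set flow lives in $\R^m$, but most of the work concerns smooth hypersurfaces in $\R^d$. There we write $x=(x',x_d)$ and $U_\rho=\{|x'|<\rho,\ |x_d|<\rho\}$, and we define $H=H^s_E$ by \eqref{FMC} with the kernel $J(z)=|z|^{-d-s}$. The open balls of the parabolic metric are called cylinders and are denoted by $Q_\rho(X)$, where $X=(x,t)$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$ and $s$.

\subsection{Geometric preliminaries}

A \emph{graphical flow} is a family of open sets $E_t\subset\R^d$, $t\in[t_-,T)$, which solves \eqref{flow} and which, in some orthonormal coordinates, consists of the subgraphs of a smooth function whose derivatives are bounded on compact time intervals. Neither these bounds nor the direction of the graph will enter our constants. The class is invariant under rigid motions, parabolic scaling and exchange of the two \emph{phases} $E_t$ and $\R^d\setminus\overline{E_t}$. We write $\Sigma_t=\pa E_t$, $\Sigma$ for its space-time track, $\nu$ for the outer normal and $D_t$ for the time derivative along the normal motion. The symbol $\iint_Q$ denotes integration over $\Sigma\cap Q$ with respect to $d\Ha^m dt$. Cylinders are assumed not to reach below $t_-$, and are cut off at $T$.

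A \emph{Jacobi field} is a bounded smooth solution on $\Sigma$ of
\begin{equation}\label{jacobi}
D_t\phi(x)=2\int_{\Sigma_t}\big(\phi(y)-\nu(x)\cdot\nu(y)\,\phi(x)\big)J(y-x)\,d\Ha^m_y .
\end{equation}
Singular integrals are principal values. The derivative of $H$ in a tangential direction $\xi$ is $2\int_{\Sigma_t}\xi\cdot\nu(y)J(y-x)\,d\Ha^m_y$, see \cite[Lemma 3.1]{JL} or \cite{SaV}. Since $D_t\nu=\nabla_{\Sigma_t}H$, every component of $\nu$ is a Jacobi field.

Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. With $J_\ell(z)=\zeta(|z|/\ell)J(z)$ we define
\[
L_\ell f(x)=2\int_{\Sigma_t}(f(y)-f(x))J_\ell(y-x)\,d\Ha^m_y,\qquad
c_\ell^2(x)=\int_{\Sigma_t}|\nu(y)-\nu(x)|^2J_\ell(y-x)\,d\Ha^m_y .
\]

The \emph{regularity scale} $r(X)$ of $X\in\Sigma$ is the supremum of the radii $\rho$ such that, in some orthonormal coordinates, the flow coincides in $Q_\rho(X)$ with the subgraph of a function $v$ with $|\nabla v|\le1$ and $|\nabla^2v|\le1/\rho$. The function $r$ is $1$-Lipschitz in the parabolic metric. We measure flatness by
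\[
\beta_E(x,\rho)=\inf_\Pi\rho^{-d}|(E\triangle\Pi)\cap B_\rho(x)|,\qquad
b(X,\rho)=\rho^{-1-s}\int_{t-\rho^{1+s}}^t\beta_{E_{t'}}(x,\rho)\,dt',
\]
where $\Pi$ runs over all half-spaces. By Taylor's formula,
\begin{equation}\label{taylor}
b(X,\rho)\le C\rho/r(Y)\qquad\text{for every }Y\in\Sigma\cap Q_\rho(X).
\end{equation}

\begin{lemma}\label{tilt}
Let $E\subset\R^d$ be a smooth open set, $\omega$ a unit vector and $e=\rho^{-m}\int_{\pa E\cap B_{2\rho}(x)}|\nu-\omega|^2\,d\Ha^m$.
\begin{itemize}
\item[(a)] $\Ha^m(\pa E\cap B_{2\rho}(x))\le C\rho^m(1+e)$.
\item[(b)] Some half-space $\Pi$ with outer normal $\omega$ satisfies $|(E\triangle\Pi)\cap B_\rho(x)|\le C\rho^de^{1/2}$.
\item[(c)] If $x\in\pa E$ and $\Pi$ is the tangent half-space at $x$, then $\int_{E\triangle\Pi}J(y-x)\,dy\le C(1+c_1^2(x))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x=0$ and $\omega=e_d$. Claim (a) follows from $1=\frac12|\nu-\omega|^2+\nu\cdot\omega$ and the divergence theorem.

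For (b) we may assume that $\rho=1$ and that $e$ is small. By (a), $\int_{\pa E\cap U_1}|\nu-\omega|\le Ce^{1/2}$. Let $f(h)$ be the fraction of the slice $U_1\cap\{y_d=h\}$ occupied by $E$. The Poincar\'e inequality on the slices gives $\int\min\{f,1-f\}\,dh\le Ce^{1/2}$. The divergence theorem gives $f(h_2)\le f(h_1)+Ce^{1/2}$ for a.e.\ $h_1<h_2$. Hence there is $h_0$ with $f\ge1/4$ below $h_0$ and $f\le1/2$ above it, and we take $\Pi=\{y_d<h_0\}$.

For (c) let $\omega=\nu(0)$ and $\rho_0=\eta(1+c_1^2(0))^{-1/(1+s)}$ with $\eta$ small. For $\rho\le\rho_0$ we have $e\le C\eta(\rho/\rho_0)^{1+s}$. So (b) gives half-spaces $\{y_d<h_\rho\}$ which differ from $E$ in $B_\rho$ by a volume at most $C\eta^{1/2}\rho^d(\rho/\rho_0)^{(1+s)/2}$. If $|h_\rho|\le\rho/2$, comparing two of them in $B_\rho$ yields
\[
|h_{2\rho}-h_\rho|\le C\eta^{1/2}\rho\,(\rho/\rho_0)^{(1+s)/2}.
\]
Since $E$ is smooth, $h_\rho=o(\rho)$. Induction over dyadic radii thus shows that $|h_\rho|$ obeys the same bound. Therefore $|(E\triangle\Pi)\cap B_\rho|\le C\rho^d(\rho/\rho_0)^{(1+s)/2}$ for $\rho\le\rho_0$. As $(1+s)/2>s$, summing over dyadic annuli bounds the integral by $C\rho_0^{-s}\le C(1+c_1^2(0))$.
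\end{proof}

\subsection{The level set flow}

We recall the following facts from \cite[Sections 3 and 4]{Imb}, see also \cite{CMP}. They hold in every dimension. For bounded Lipschitz $u_0$ the equation
\begin{equation}\label{level}
\pa_tu+|\nabla u|\,H^s_{\{u(\cdot,t)\ge u(x,t)\}}(x)=0
\end{equation}
has a unique bounded continuous viscosity solution with initial value $u_0$. The comparison principle holds, so the Lipschitz constant in $x$ does not increase, and $u$ is constant outside any ball outside which $u_0$ is constant. Locally uniform limits of solutions are solutions, and so are continuous monotone functions of solutions.

For a closed set $K$ the level set flow is $\F_t(K)=\{u(\cdot,t)\ge0\}$, where $u_0$ is any bounded Lipschitz function with $\{u_0\ge0\}=K$. Thus $K_t=\F_t(K_0)$. The maps $\F_t$ form a monotone semigroup. Write $K^\mu=\{\dist(\cdot,K)\le\mu\}$. The choice $u_0=-\min\{\dist(\cdot,K),1\}$ shows that, for $\mu<1$,
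\begin{equation}\label{outer}
\F_t(K^\mu)\supset\F_t(K)^\mu\qquad\text{and}\qquad\bigcap_{\mu>0}\F_t(K^\mu)=\F_t(K).
\end{equation}

Finally, let $\mathcal A$ be one of the closed sets $\{u\ge\lambda\}$ or $\{u\le\lambda\}$, with time slices $A_t$. Then $\chi_{\mathcal A}$ is a subsolution of \eqref{level}. By \cite[Definition 2]{Imb} this has the following consequence. If $\varphi$ is smooth, $\varphi|_{\mathcal A}$ has a local minimum at $(x,t)$ with $t>0$, and $\nabla\varphi(x,t)\neq0$, then
\begin{equation}\label{visc}
\pa_t\varphi(x,t)\le-|\nabla\varphi(x,t)|\,H^s_{A_t}(x).
\end{equation}
The curvature is well defined in $(-\infty,\infty]$ because $A_t$ has an exterior ball at $x$.

\subsection{The equation for graphs}

Let $F(p)=\int_0^p(1+q^2)^{-(d+s)/2}dq$. For the subgraph of $v:\R^m\to\R$ one has, see \cite{BFV,CN1},
\[
H=2\int_{\R^m}F\Big(\frac{v(x)-v(y)}{|x-y|}\Big)\frac{dy}{|x-y|^{m+s}} .
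\]
After symmetrizing, \eqref{flow} becomes $\pa_tv=\mathcal L_{a[v]}v$, where
\begin{gather*}
\mathcal L_av(x)=\int_{\R^m}\frac{v(x+z)+v(x-z)-2v(x)}{|z|^{m+1+s}}\,a(x,z,t)\,dz,\\
a[v]=\sqrt{1+|\nabla v(x)|^2}\int_0^1F'\Big(\xi\,\frac{v(x+z)-v(x)}{|z|}+(1-\xi)\frac{v(x)-v(x-z)}{|z|}\Big)d\xi .
\end{gather*}
The following consequences of Schauder theory are proved in the Appendix. Results like (a) can also be found in \cite{AFW}.

\begin{theorem}\label{schauder}
\begin{itemize}
\item[(a)] If $v_0$ and all its derivatives are bounded, there is a graphical flow starting from the subgraph of $v_0$, on a time interval whose length depends only on $\|v_0\|_{C^2}$.
\item[(b)] There is $L_0>0$ with the following property. If a graphical flow coincides in $U_1\times[-1,0]$ with the subgraph of $v$, where $|v|\le1/2$ and $|\nabla v|\le L_0$, then $|\nabla^kv|+|\pa_t\nabla^kv|\le C_k$ for $|x'|\le1/2$, $t\in[-1/2,0]$ and all $k$.
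\end{itemize}
\end{theorem}

\section{Flatness implies regularity}

Throughout this section $(E_t)$ is a graphical flow. Fix a point $z$ and let $\delta(t)=\dist(z,\Sigma_t)$. Suppose that $z\notin\overline{E_t}$, let $B=B_{\delta}(z)$ and let $y\in\Sigma_t\cap\pa B$. For almost every such $t$,
\[
\delta'(t)=H(y)=-\omega_0\delta^{-s}+2\int_{(E_t\cup B)^c}J(p-y)\,dp ,
\]
where $\omega_0$ is the curvature of the unit ball. The case $z\in E_t$ is symmetric. Hence
\begin{equation}\label{ball}
\frac{d}{dt}\dist(z,\Sigma_t)^{1+s}\ge-C_0 .
\end{equation}
If $E_t$ fills at most a quarter of $B_{\sigma\delta}(y)$, the last integral is at least $c(\sigma\delta)^{-s}$. Choosing $\sigma$ small, we find $\eta_0\in(0,|B_1|)$ such that
\begin{equation}\label{ball2}
\frac{d}{dt}\dist(z,\Sigma_t)^{1+s}\ge4\qquad\text{if one of the phases has volume at most $\eta_0\delta^d$ in $B_{2\delta}(z)$.}
\end{equation}
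Note that the small phase cannot be the one containing $z$.

\begin{lemma}\label{density}
If $(x,t)\in\Sigma$, then
\[
\int_{t-\rho^{1+s}}^t\min\big\{|E_{t'}\cap B_\rho(x)|,\,|B_\rho(x)\setminus E_{t'}|\big\}\,dt'\ge c\rho^{\bar d}.
\]
\end{lemma}

\begin{proof}
Let $(x,t)=0$ and $\rho=1$. Let $\mathcal M\subset B_1\times(-1,0)$ be the set whose slice at each time is the smaller phase in $B_1$. Suppose that $|\mathcal M|$ is very small compared with a small constant $\eta$. By the weak type estimate for the maximal function, there is $(z,t_0)\notin\Sigma$ with $|z|<1/100$ and $t_0\in(-1/50,-1/100)$ such that
\[
|\mathcal M\cap Q_\varrho(z,t_0)|\le\eta\varrho^{\bar d}\qquad\text{for all }\varrho>0 .
\]
Let $g(t)=\dist(z,\Sigma_t)^{1+s}$. We claim that $g(t_0+\tau)\ge\tau$ for every $\tau=2^{-j}|t_0|$, $j\ge0$. This holds for large $j$. Assume it for some $\tau\le|t_0|/2$.

Call $t\in[t_0+\tau,t_0+2\tau]$ bad if the slice of $\mathcal M$ has volume more than $\eta_0(\tau/2)^{d/(1+s)}$ in the ball of radius $2(3\tau)^{1/(1+s)}$ around $z$. This ball lies in $B_1$. If $\eta$ is small, the bad times have measure at most $\tau/(2C_0+8)$. At the other times \eqref{ball2} gives $g'\ge4$ as long as $\tau/2\le g\le3\tau$. By \eqref{ball}, $g$ loses less than $\tau/2$ during the bad times. So $g$ stays above $\tau/2$, reaches $3\tau$, and satisfies $g(t_0+2\tau)\ge2\tau$.

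The claim for $j=0$ gives $\dist(z,\Sigma_0)>|z|$, which contradicts $0\in\Sigma_0$.
\end{proof}

\begin{lemma}\label{lipschitz}
For every $L\in(0,1)$ there is $\eps>0$ with the following property. If $\{x_d<-\eps\}\subset E_t\subset\{x_d<\eps\}$ inside $U_2$ for all $t\in[-2,0]$, then $E_t\cap U_1$ is the subgraph of an $L$-Lipschitz function for all $t\in[-1,0]$.
\end{lemma}

\begin{proof}
Let $\gamma=s/4$. Let $\omega(\ell)=\ell-\ell^{1+\gamma}$ up to the point where $\omega'=1/2$, and let $\omega$ be affine afterwards. Fix $|x_0'|<1$ and $t_0\in[-1,0]$. For $\sigma\ge0$ put
\[
\lambda(p',h,t)=\big(|h|^2+|p'-x_0'|^4+|t-t_0|^4+\sigma^2\big)^{1/2}.
\]
It suffices to prove, for $\sigma=0$, that
\begin{equation}\label{twopoint}
p_d-q_d\le L\omega\big(\lambda(p',p'-q',t)\big)\qquad\text{for }t\in[-2,t_0],\ \ p,q\in\overline{U_{3/2}},\ \ p\in\overline{E_t},\ \ q\notin E_t .
\end{equation}
The inequality is strict for large $\sigma$. If it fails for $\sigma=0$, then for some $\sigma>0$ it holds, with equality at some $(x,y,t)$. Let $h=x'-y'$ and $\ell=\lambda(x',h,t)$. Then $\ell\le4\eps/L$, which we may take as small as we wish. Both $x$ and $y$ lie on $\Sigma_t$, close to $(x_0',0)$, and $t$ is close to $t_0$. The function
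\[
\psi(z')=L\omega(\lambda(x'+z',h,t))-L\omega(\ell)
\]
satisfies $\psi(0)=0$, $|\nabla\psi|\le C\ell^{1/2}$ and $|\nabla^2\psi|\le C$ for $|z'|\le2\ell^{1/2}$. We cut it off outside $|z'|\le\ell^{1/2}$ so that these bounds hold on all of $\R^m$.

\smallskip
\emph{Upper bound for $H(x)-H(y)$.} By \eqref{twopoint}, $E_t$ has an exterior ball at $x$ and an interior ball at $y$, both of radius $c\ell$. Hence $H(x)\ge-C\ell^{-s}$ and $H(y)\le C\ell^{-s}$. Near $x$ and $y$ the surface is a graph, with gradients $P+\nabla\psi(0)$ and $P$ respectively, where $|P|\le1$. Differentiating \eqref{twopoint} in time gives
\[
\sqrt{1+|P+\nabla\psi(0)|^2}\,H(x)-\sqrt{1+|P|^2}\,H(y)\le C\ell^{1/2}.
\]
Therefore
\begin{equation}\label{upper}
|H(x)|+|H(y)|\le C\ell^{-s},\qquad H(x)-H(y)\le C+C\ell^{1/2-s}.
\end{equation}

\emph{Lower bound for $H(x)-H(y)$.} Let $A=E_t-x$, $A'=E_t-y$ and $T(z)=z+\psi(z')e_d$. Let $\Pi$ be the tangent half-space of $A'$ at $0$. The interior ball gives $\int_{\Pi\setminus A'}J\le C\ell^{-s}$, and then \eqref{upper} gives $\int_{\Pi\triangle A'}J\le C\ell^{-s}$. The map $T$ preserves volume, $|J\circ T-J|\le C\ell^{1/2}J$, and $|H^s_{T\Pi}(0)|\le C$. Thus
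\begin{equation}\label{shear}
H^s_{TA'}(0)=H^s_{T\Pi}(0)+2\int(\chi_\Pi-\chi_{A'})\,J\circ T\,dz\ge H(y)-C-C\ell^{1/2-s}.
\end{equation}
Apply \eqref{twopoint} to $p=x+z$ and $q=y+T^{-1}z$. It shows that $A\subset TA'$ in the region $\{|z'|\le\ell^{1/2},\ |z_d|\le1\}$. Let $S$ be the part of $TA'\setminus A$ in this region. Then
\begin{equation}\label{gain}
H(x)-H^s_{TA'}(0)\ge2\int_SJ\,dz-C\ell^{-s/2}.
\end{equation}

To estimate $S$, define the mean height $v(p')=|\{p_d\in(-1,1):p\in E_t\}|-1$. By \eqref{twopoint},
\[
v(p')-v(q')\le L\omega(\lambda(p',p'-q',t)).
\]
The vertical line through $z'$ meets $S$ in a set of length
\[
g(z')=L\omega(\ell)+\psi(z')+v(y'+z')-v(x'+z').
\]
Since $y'+h=x'$, two terms cancel in the sum $g(z')+g(z'+h)$. For $|z'|\le\ell$ we obtain
\begin{align*}
g(z')+g(z'+h)&\ge2L\omega(\ell)-C\ell^{3/2}-\big(v(x'+z'+h)-v(y'+z')\big)\\
&\ge L\big(2\omega(\ell)-\omega(2\ell)\big)-C\ell^{3/2}\ge cL\ell^{1+\gamma}.
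\end{align*}
Moreover, \eqref{twopoint} with $q=y$ and with $p=x$ shows that $S\cap\{|z'|\le2\ell\}\subset B_{C\ell}$. Hence $\int_SJ\ge cL\ell^{\gamma-s}$. Combining this with \eqref{upper}, \eqref{shear} and \eqref{gain} gives
\[
cL\ell^{-3s/4}\le C\ell^{-s/2}+C\ell^{1/2-s},
\]
which is false for small $\ell$.
\end{proof}

\begin{theorem}\label{epsreg}
There are $\eps_0,\sigma_0\in(0,1)$ such that if $X\in\Sigma$ and $b(X,\rho)\le\eps_0$, then $r(X)\ge\sigma_0\rho$. Moreover, the function describing $\Sigma$ in $Q_{\sigma_0\rho}(X)$ satisfies $|\nabla^kv|+\rho^{1+s}|\pa_t\nabla^kv|\le C_k\rho^{1-k}$ for $k\ge1$, and $|\pa_tv|\le C\rho^{-s}$.
\end{theorem}

\begin{proof}
Let $X=0$ and $\rho=1$, and let $\Pi_t$ be a half-space realizing $\beta_{E_t}(0,1)$. We choose first $\sigma$ and then $\eps_0$ small. Put $t_1=-\sigma$ and $t_0=t_1-\sigma^{1+s}$.

Let $(y,t)\in\Sigma$ with $|y|\le1/2$ and $t\in\{t_0,t_1\}$. By Lemma \ref{density}, both phases have volume at least $c\sigma^d$ in $B_\sigma(y)$ for a fixed fraction of the times $t'\in(t-\sigma^{1+s},t)$. If $\eps_0$ is small, then for half of these times
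\begin{equation}\label{planes}
\beta_{E_{t'}}(0,1)<c\sigma^d,\qquad\text{and hence}\qquad\pa\Pi_{t'}\cap B_\sigma(y)\neq\emptyset .
\end{equation}
Use this with $t=t_0$. By Fubini's theorem, the points of $B_{1/4}$ within distance $C_0^{1/(1+s)}\sigma$ of $\Sigma_{t_0}$ form a set of volume at most $C\sigma$. By \eqref{ball} the other points of $B_{1/4}$ do not change phase during $[t_0,t_1]$. So the sets $E_{t'}$ with $t'\in[t_0,t_1]$ differ from each other in $B_{1/4}$ by a volume at most $C\sigma$.

Now use \eqref{planes} with $t=t_1$. Every $y\in\Sigma_{t_1}\cap B_{1/8}$ is within distance $\sigma$ of the boundary of a half-space which differs from $E_{t_1}$ in $B_{1/4}$ by a volume at most $C\sigma$. Such points $y$ exist by \eqref{ball}, since $0\in\Sigma_0$. Fix one of these half-spaces, $\Pi$. All the others have their boundaries within $C\sigma$ of $\pa\Pi$ in $B_{1/6}$. Therefore $E_{t_1}$ coincides with $\Pi$ in $B_{1/8}$, outside the $C\sigma$-neighborhood of $\pa\Pi$.

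By \eqref{ball}, applied to balls of radius $1/32$, the same holds in $B_{1/32}$ for all $|t|\le\sigma$, with a larger $C$. In particular $\dist(0,\pa\Pi)\le C\sigma$. After rescaling by the factor $(\sigma/8)^{1/(1+s)}$, the flow has flatness $C\sigma^{s/(1+s)}$ in $U_2\times[-8,8]$. We conclude by Lemma \ref{lipschitz} and Theorem \ref{schauder}(b).
\end{proof}

\section{Regularity estimates from a positive Jacobi field}

In this section $(E_t)$ is a graphical flow, $\phi$ is a positive Jacobi field and $w=\log\phi$. We define
\[
\Gamma(x)=\int_{\Sigma_t\cap\{w(y)\ge w(x)+2\}}e^{w(y)-w(x)}J(y-x)\,d\Ha^m_y .
\]
The first lemma allows us to localize with no a priori bound on the area or on the velocity.

\begin{lemma}\label{pointwise}
There are $\kappa_0\in(0,1/3)$ and $C_1\ge 1$ with the following property. Let $\kappa\le\kappa_0$ and $\ell\ge1$. Let $\psi(x,t)$ be a smooth function with $|\nabla\psi|\le\kappa$, $|\nabla^2\psi|\le\kappa$, and $|\psi(y,t)-\psi(x,t)|\le\kappa$ for $|y-x|\le2\ell$. Then on $\Sigma$
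\[
(D_t-L_\ell)(w+\psi)\ge\pa_t\psi+\tfrac12c_\ell^2+\Gamma-C_1(\kappa+\ell^{-1-s}).
\]
\end{lemma}

\begin{proof}
By \eqref{jacobi}, $D_tw=2\int(e^{w(y)-w(x)}-\nu(x)\cdot\nu(y))J$. We split $J=J_\ell+(J-J_\ell)$. By the divergence theorem,
\[
\Big|\int_{\Sigma_t}\nu\,(J-J_\ell)\,d\Ha^m\Big|\le\int_{\R^d}|\nabla(J-J_\ell)|\,dz\le C\ell^{-1-s}.
\]
Since $e^a-1\ge a+\frac12e^a\chi_{\{a\ge2\}}$, we obtain $D_tw\ge L_\ell w+c_\ell^2+\Gamma-C\ell^{-1-s}$.

It remains to estimate the terms with $\psi$. Let $\Pi$ be the tangent half-space at $x$ and $I=\int_{E_t\triangle\Pi}J(y-x)\,dy$. Then $|D_t\psi-\pa_t\psi|\le\kappa|H|\le2\kappa I$. The function $f(y)=(\psi(y)-\psi(x))J_\ell(y-x)$ satisfies $|\nabla f(y)|\le C\kappa J(y-x)$. By the divergence theorem again,
\[
L_\ell\psi(x)=\int_{\Sigma_t}f\,|\nu-\nu(x)|^2\,d\Ha^m+2\int_{\pa\Pi}f\,d\Ha^m+2\int(\chi_{E_t}-\chi_\Pi)\,\nabla f\cdot\nu(x)\,dy .
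\]
The three terms are bounded by $\kappa c_\ell^2$, $C\kappa$ and $C\kappa I$. Lemma \ref{tilt}(c) gives $I\le C(1+c_\ell^2)$, and the claim follows if $\kappa_0$ is small.
\end{proof}

\begin{proposition}\label{harnack}
Let $Y=(y,t)\in\Sigma$ and $M\ge1$. Assume that $w\ge0$ on $\Sigma\cap Q_1(Y)$ and $w(Y)\le M$.
\begin{itemize}
\item[(a)] $r(Y)\ge e^{-CM}$.
\item[(b)] If $\rho\le1/(CM)$ and $M'\ge CM$, then
\[
\int_{t-\rho^{1+s}}^t\Ha^m\big(\Sigma_{t'}\cap B_\rho(y)\cap\{w\ge M'\}\big)\,dt'\le e^{-M'/2}\rho^{m+1+s}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We begin with a minimum principle. Let $0\in\Sigma_0$. Let $\psi(x)\ge0$ be as in Lemma \ref{pointwise}, with $\psi(0)=0$ and $\psi\ge P$ outside $B_R$. Suppose that $w\ge0$ in $\overline{B_{R+2\ell}}\times[-\tau,0]$ and that
\begin{equation}\label{budget}
w(0,0)+C_1(\kappa+\ell^{-1-s})\tau<P .
\end{equation}
Let $\mu(t)$ be the minimum of $w+\psi$ on $\Sigma_t\cap\overline{B_{R+2\ell}}$. As long as $\mu(t)<P$, the minimum points $x_t$ lie in $B_R$, so that $L_\ell(w+\psi)(x_t)\ge0$. There $\mu$ is locally Lipschitz, and Lemma \ref{pointwise} gives
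\[
\mu'(t)\ge\tfrac12c_\ell^2(x_t)+\Gamma(x_t)-C_1(\kappa+\ell^{-1-s})\qquad\text{for a.e.\ }t .
\]
Going backward from $t=0$ and using \eqref{budget}, we see that $0\le\mu<P$ on $[-\tau,0]$ and
\begin{equation}\label{minpr}
\int_{-\tau}^0\big(\tfrac12c_\ell^2(x_t)+\Gamma(x_t)\big)\,dt\le P .
\end{equation}

\textbf{Claim (a):} Fix a smooth $\psi_0$ with $\|\psi_0\|_{C^2}\le1$, $0\le\psi_0\le c_0$, $\psi_0(0)=0$, and $\psi_0=c_0$ outside $B_1$. Take
\[
\psi=\kappa\psi_0,\qquad\ell=1/\kappa,\qquad R=1,\qquad P=c_0\kappa,\qquad\tau=c_0/(4C_1).
\]
Then \eqref{budget} holds if $w(0,0)\le c_0\kappa/4$. By Lemma \ref{tilt}(b), $c_\ell^2(x_t)\ge c\beta_{E_t}(0,1)^2$. So \eqref{minpr} gives $b(0,\tau^{1/(1+s)})\le C\kappa^{1/2}$. We fix $\kappa$ so small that Theorem \ref{epsreg} applies. After rescaling and multiplying $\phi$ by a constant, we have found $\delta,c>0$ such that for all $X\in\Sigma$
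\begin{equation}\label{almostmin}
w(X)\le\inf_{\Sigma\cap Q_\rho(X)}w+\delta\qquad\Longrightarrow\qquad r(X)\ge c\rho .
\end{equation}

Let $\theta\le c/4$ be small and $w_j=\inf_{\Sigma\cap Q_{\theta^j}(Y)}w\in[0,M]$. There is $j\le M/\delta$ with $w_{j+1}<w_j+\delta$. Pick $X\in\Sigma\cap Q_{\theta^{j+1}}(Y)$ with $w(X)\le w_j+\delta$. By \eqref{almostmin} with $\rho=\theta^j/2$ we get $r(X)\ge2\theta^{j+1}$. Hence $r(Y)\ge\theta^{j+1}\ge e^{-CM}$.

\textbf{Claim (b):} Rescale so that $Y=0$ and $\rho=1$. Then $w\ge0$ in $Q_{CM}$. Take
\[
\psi=\tfrac{\kappa_0}{2}\big(\sqrt{1+|x|^2}-1\big),\qquad\kappa=\kappa_0,\qquad\ell=\tau=1,\qquad P=M+2C_1,
\]
and let $R$ be a fixed multiple of $M$. Since $w(x_t)<P$, for $M'\ge P+2$ we have
\[
\Gamma(x_t)\ge(2R)^{-d-s}e^{M'-P}\,\Ha^m(\Sigma_t\cap B_1\cap\{w\ge M'\}).
\]
The claim follows from \eqref{minpr}.
\end{proof}

The next proposition is the central estimate. It says that when there is little dissipation, the irregular set looks $m$-dimensional.

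\begin{proposition}\label{onestep}
Let $A\ge1$. For every sufficiently small $\theta$ there is $\eps=\eps(A,\theta)>0$ with the following property. If $\phi\ge1$ on $\Sigma\cap Q_1$ and $\iint_{Q_1}H^2\le\eps$, then every $\theta$-separated subset of
\[
S=\{Y\in\Sigma\cap Q_{1/2}:\ r(Y)\le4\theta,\ \phi(Y)\le\theta^{-A}\}
\]
has at most $C(A\log(1/\theta))^4\,\theta^{-m}$ points.
\end{proposition}

\begin{proof}
Let $M=C'A\log(1/\theta)$ and $\ell=c'/M$, where $C'$ is large and $c'$ is small. We bound the integral of $c_\ell^2$ over $Q_{3/4}\cap\{w<M\}$ from above and from below.

\smallskip
\emph{Upper bound.} Let $\psi=(M+1)\psi_0$, where $\psi_0\ge0$ is a fixed smooth function of $(x,t)$ which equals $0$ on $Q_{3/4}$ and $1$ outside $Q_{7/8}$. Lemma \ref{pointwise}, applied at scale $\ell$, gives
\[
(D_t-L_\ell)(w+\psi)\ge\tfrac12c_\ell^2-C_2M^2 .
\]
Let $\Psi$ be a smooth convex function with $\Psi'=-1$ on $(-\infty,M]$ and $\Psi=0$ on $[M+1,\infty)$. On $\Sigma\cap Q_1$ put $f=\Psi(w+\psi)$ and $f_1=|\Psi'(w+\psi)|$. Both functions vanish outside $Q_{7/8}$, and we extend them by zero. By convexity,
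\[
(D_t-L_\ell)f\le f_1\big(C_2M^2-\tfrac12c_\ell^2\big).
\]
By symmetry of the kernel, $\int_{\Sigma_t}L_\ell f=0$. Moreover $\frac{d}{dt}\int_{\Sigma_t}f=\int_{\Sigma_t}(D_tf-fH\operatorname{div}\nu)$. Integrating in time, we obtain
\begin{equation}\label{integrated}
\frac14\iint f_1c_\ell^2\le\iint_{Q_1}\big(C_2M^2-\tfrac14c_\ell^2\big)_++\iint f\,|H|\,|\operatorname{div}\nu| .
\end{equation}

If $c_\ell^2(x)\le4C_2M^2$, Lemma \ref{tilt}(a) gives $\Ha^m(\Sigma_t\cap B_\ell(x))\le CM\ell^m$. The set of such points in $B_1$ is covered by $C\ell^{-d}$ of these balls, so its area is at most $CM^2$. Hence the first term on the right of \eqref{integrated} is at most $CM^4$.

On the support of $f$ we have $w\le M+1$, so $r\ge\rho_0:=e^{-CM}$ by Proposition \ref{harnack}(a). Thus $|\operatorname{div}\nu|\le C/\rho_0$ there, and the support has area at most $C/\rho_0$ at each time. Since $f\le M+1$, the last term in \eqref{integrated} is at most $CM\rho_0^{-3/2}\eps^{1/2}$. We choose $\eps$ so that this is at most $1$, and conclude that
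\begin{equation}\label{curvbound}
\iint_{Q_{3/4}\cap\{w<M\}}c_\ell^2\le CM^4 .
\end{equation}

\emph{Lower bound.} Let $Y=(y,t)\in S$ and $\varrho=5\theta/\sigma_0$. For small $\theta$ we have $3\varrho\le\ell$. By Theorem \ref{epsreg}, $b(Y,\varrho)>\eps_0$. Write $\beta(t')=\beta_{E_{t'}}(y,\varrho)$. By Lemma \ref{tilt}(b),
\[
c_\ell^2\ge c\varrho^{-1-s}\beta(t')^2\qquad\text{on }\Sigma_{t'}\cap B_\varrho(y).
\]
By the relative isoperimetric inequality, this set has area at least $c\varrho^m\beta(t')$. By Proposition \ref{harnack}(b), applied in $Q_{1/4}(Y)$, its part in $\{w\ge M\}$ has area at most $\theta\varrho^m$ on average over $t'\in(t-\varrho^{1+s},t)$. Since $\beta\le C$, Jensen's inequality gives
\[
\iint_{Q_\varrho(Y)\cap\{w<M\}}c_\ell^2\ge(c\eps_0^3-C\theta)\varrho^m\ge c\theta^m .
\]
For $\theta$-separated points $Y$ the cylinders $Q_\varrho(Y)\subset Q_{3/4}$ have bounded overlap. The claim follows from \eqref{curvbound}.
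\end{proof}

\begin{theorem}\label{apriori}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $\Lambda\ge1$, and assume that $\phi\ge1$ on $\Sigma\cap Q_1$ and $\iint_{Q_1}(\phi+H^2)\le\Lambda$. Then for $\rho\le1/\Lambda$ the set $\{X\in\Sigma\cap Q_{1/2}:r(X)\le\rho\}$ can be covered by
\[
C_\delta\,\Lambda\,\rho^{-(m+1-s)-\delta}
\]
cylinders of radius $\rho$.
\end{theorem}

\begin{proof}
Let $A=1/\delta\ge 1$, let $\theta$ be small depending on $\delta$, and let $\eps$ be given by Proposition \ref{onestep}. Choose $N$ with $\theta^{N+1}<\rho\le\theta^N$. We may assume $N\ge1$. For $X$ in the set to be covered and $1\le j\le N$, put
\[
\mu_j(X)=\inf_{\Sigma\cap Q_{\theta^j}(X)}\phi .
\]
By Lemma \ref{density} and the relative isoperimetric inequality, $\iint_{Q_{\theta^N}(X)}1\ge c\theta^{N(m+2)}$. Hence
\[
1\le\mu_1\le\dots\le\mu_N\le C\Lambda\theta^{-N(m+2)}\le\theta^{-CN}.
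\]
It follows that the set $\mathcal B(X)=\{j<N:\mu_{j+1}\ge\theta^{-A}\mu_j\}$ has at most $C\delta N$ elements. Let $i(X)$ be the largest $j\in\{1,\dots,N\}$ with
\[
\iint_{Q_{\theta^j}(X)}H^2>\eps\,(\theta^j/2)^{m+1-s},
\]
and let $i(X)=0$ if there is none.

Let $S'$ be the set of points with given values $\mathcal B$ and $i$. Let $n_j$ be the largest cardinality of a $\theta^j/8$-separated subset of $S'$. By the definition of $i$ and bounded overlap,
\[
n_i\le C_\delta\Lambda\,\theta^{-i(m+1-s)}.
\]
For every $j$ we have the trivial bound $n_{j+1}\le C\theta^{-\bar d}n_j$. We claim that
\begin{equation}\label{goodstep}
n_{j+1}\le\theta^{-m-\delta}n_j\qquad\text{if }i<j<N\text{ and }j\notin\mathcal B .
\end{equation}

Indeed, $S'$ is covered by $n_j$ cylinders $Q_{\theta^j/8}(X_0)$ with $X_0\in S'$. Fix one of them and let $\mu$ be the infimum of $\phi$ on $\Sigma\cap Q_{\theta^j/2}(X_0)$. Every $X\in S'\cap Q_{\theta^j/8}(X_0)$ satisfies $\mu_j(X)\le\mu$. As $j\notin\mathcal B$, there is $Y\in\Sigma\cap Q_{\theta^{j+1}}(X)$ with $\phi(Y)\le\theta^{-A}\mu$. Also $r(Y)\le r(X)+\theta^{j+1}\le2\theta^{j+1}$. Rescale $Q_{\theta^j/2}(X_0)$ to unit size and divide $\phi$ by $\mu$. Since $j>i$, Proposition \ref{onestep} applies, and the points $Y$ belong to the set $S$ defined there. This gives $n_{j+1}\le C(A\log(1/\theta))^4\theta^{-m}n_j$, and \eqref{goodstep} follows for small $\theta$.

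We use the trivial bound for $j\in\mathcal B\cup\{i\}$ and \eqref{goodstep} for the other $j\ge i$. The result is
\[
n_N\le C_\delta\Lambda\,\theta^{-N(m+1-s)-C\delta N}.
\]
There are at most $(N+1)2^N\le\theta^{-\delta N}$ pairs $(\mathcal B,i)$. This proves the theorem with $C\delta$ in place of $\delta$.
\end{proof}

\section{Approximation of the flow \eqref{flow} by graphs}

For $K\subset\R^m$ one has $H^s_{K\times\R}=c_*H^s_K$, with $c_*=c_*(n,s)>0$. We change the unit of time for the flow in $\R^m$ so as to absorb this constant. This does not affect the Main Theorem. For functions on $\R^m$ we write
\[
[u]=\int_{\R^m}\int_{\R^m}\frac{|u(x)-u(y)|}{|x-y|^{m+s}}\,dx\,dy,
\]
and we recall that $[u]\le C(\|u\|_{L^1}+\|\nabla u\|_{L^1})$.

\begin{proposition}\label{graphs}
Let $u_0$ be $1$-Lipschitz and constant outside a compact set, and let $u$ solve \eqref{level}. For $\eps\in(0,1)$ there are graphical flows $E^\eps_t=\{x_d<u^\eps(x',t)/\eps\}$, defined for all $t\ge0$, such that
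\[
|\nabla u^\eps|\le1,\qquad\iint H^2\le\frac{C[u_0]}{\eps},\qquad u^\eps\to u\ \text{ locally uniformly as }\eps\to0 .
\]
Moreover $[u(\cdot,t)]\le[u_0]$ for all $t$.
\end{proposition}

\begin{proof}
We may assume that $u_0$ has compact support. Let $\eps v_0$ be a mollification of $u_0$ at scale $\eps$. Let $v$ be a solution given by Theorem \ref{schauder}(a), continued to a maximal interval $[0,T)$, and put $u^\eps=\eps v$.

On compact time intervals $a[v]$ is bounded, and $g(x)=(1+|x|^2)^{-(m+1)/2}$ satisfies $|\mathcal L_{a[v]}g|\le Cg$ with $C$ depending on this bound. The maximum principle then shows that $|v|\le\|v_0\|_\infty$ and $v=O(|x|^{-m-1})$. By interpolation, all derivatives of $v$ are $O(|x|^{-m-1/2})$.

In particular $\nu_d\to1$ at infinity. By \eqref{jacobi} the minimum of $\nu_d$ is nondecreasing, so $|\nabla v|\le1/\eps$. Therefore
\begin{equation}\label{field}
\phi=(1+\eps^{-2})^{1/2}\,\nu_d\qquad\text{is a Jacobi field with}\qquad1\le\phi\le2/\eps .
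\end{equation}
If $T$ were finite, Proposition \ref{harnack}(a) would bound $\|v(\cdot,t)\|_{C^2}$ up to time $T$, and Theorem \ref{schauder}(a) would extend the solution. Hence $T=\infty$. (Global smoothness is also the subject of \cite{CN1}.)

Let $G(p)=\int_0^pF$ and
\[
\mathcal P(v)=\int_{\R^m}\int_{\R^m}G\Big(\frac{v(x)-v(y)}{|x-y|}\Big)\frac{dx\,dy}{|x-y|^{m-1+s}} .
\]
The decay of $v$ allows us to differentiate, and we find $\frac{d}{dt}\mathcal P(v)=\int H\,\pa_tv\,dx=-\int_{\Sigma_t}H^2\,d\Ha^m$. Since $0\le G(p)\le F(\infty)|p|$, we have $\eps\mathcal P(v_0)\le F(\infty)[u_0]$. This proves the bound on $\iint H^2$.

By \eqref{ball}, every point of $\Sigma_t$ is within $C(t-t')^{1/(1+s)}$ of $\Sigma_{t'}$ for $t'<t$. So the functions $u^\eps$ are equicontinuous. Let $\bar u$ be a locally uniform limit. The functions $\arctan(u^\eps(x',t)-\eps x_d)$ are classical solutions of \eqref{level} in $\R^d$, so $\bar u(x',t)$ is a viscosity solution in $\R^d$. Testing with functions independent of $x_d$ shows that $\bar u$ is a solution in $\R^m$. By uniqueness $\bar u=u$. Finally $\eps G(p/\eps)\to F(\infty)|p|$, so the last claim follows from Fatou's lemma.
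\end{proof}

We denote by $\hat b$ the flatness $b$ computed for the sets $K_t\times\R\subset\R^d$.

\begin{lemma}\label{transfer}
Let $(x,t)\in\pa\K$ and $\rho^{1+s}<t$.
\begin{itemize}
\item[(a)] $\int_{t-\rho^{1+s}}^t\min\{|K_{t'}\cap B_\rho(x)|,|B_\rho(x)\setminus K_{t'}|\}\,dt'\ge c\rho^{m+1+s}$.
\item[(b)] If $(x,t)\in\Sing\K$, then $\hat b((x,z,t),\rho)\ge\eps_0$ for all $z\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Proposition \ref{graphs} to $u_0=-\min\{\dist(\cdot,K_0),1\}$. Let $E^j_t=\{x_d<(u^{\eps_j}(x',t)+1/j)/\eps_j\}$, where $\eps_j\to0$ sufficiently fast. Then each compact subset of $\K\times\R$ is eventually contained in $E^j$, and each compact subset of the complement is eventually disjoint from $E^j$. Hence the characteristic functions converge pointwise, and $X=(x,z,t)$ is a limit of points $X_j$ on the boundary of $E^j$. Claim (a) follows from Lemma \ref{density} by dominated convergence.

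Suppose that $\hat b(X,\rho)<\eps_0$. Then Theorem \ref{epsreg} applies to $E^j$ at $X_j$ for large $j$. By the Arzel\`a-Ascoli theorem, $\K\times\R$ is near $X$ the closed subgraph of a function which is Lipschitz together with all its space derivatives. The curvatures converge pointwise and boundedly, so the time integrated form of \eqref{flow} passes to the limit. As $\K\times\R$ is a cylinder, the point $(x,t)$ is regular.
\end{proof}

\section{Proof of the Main Theorem}

Fix $R$ with $\pa K_0\subset B_{R-2}$. Constants may now depend on $R$. Let $T^*$ be the supremum of the times at which $K_t$ is neither empty nor all of $\R^m$. There are no boundary points after $T^*$. For integers $k\ge1$ put
\[
\mu_k=2^{-k},\qquad\tau_k=2^{-\sqrt k}.
\]
Thus $\sum_k\tau_k^\alpha<\infty$ and $\mu_k^\alpha/\tau_k\to0$ for every $\alpha>0$. We call a time $t>2\tau_k$ \emph{$k$-amplifying} if
\[
\F_{4\tau_k}\big((K_{t-2\tau_k})^{\mu_k}\big)\supset(K_{t+2\tau_k})^{2\mu_k},
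\]
and \emph{$k$-stable} otherwise. Let $Z$ consist of $T^*$, if it is finite and positive, and of the times in $(0,T^*)$ which are $k$-amplifying for all large $k$. The following is a more precise form of the Main Theorem.

\begin{theorem}\label{precise}
The set $Z$ has Hausdorff dimension zero, and $\dim_P(\Sing\K\setminus(\R^m\times Z))\le m-s$. If $\sup_t[\chi_{K_t}]<\infty$, then also $\dim_P(\pa\K\cap(\R^m\times Z))\le m-s$.
\end{theorem}

\begin{proof}
\textbf{Step 1:} (\emph{The exceptional times.})

It suffices to treat the set $Z'$ of times in a fixed interval $[a,b]\subset(0,T^*)$ which are $k$-amplifying for all $k\ge k_0$. Let $k_1\ge k_0$ be so large that $2\tau_{k_1}<a$ and $b+2\tau_{k_1}<T^*$. Put $Z_{k_1}=Z'$. As long as $Z_k\neq\emptyset$, choose $t_k\in Z_k$ with $t_k>\sup Z_k-\tau_k$, and let $Z_{k+1}=Z_k\cap(-\infty,t_k-4\tau_k]$.

Suppose that the process never stops. The intervals $(t_k-2\tau_k,t_k+2\tau_k)$ are disjoint, and those with larger $k$ come earlier. Fix $k$ and follow the flow of $K_0^{\mu_k}$. By \eqref{outer} it contains $(K_t)^{\mu_k}$ for all $t$. After the $k$th interval it contains $(K_t)^{\mu_{k-1}}$, after the next one it contains $(K_t)^{\mu_{k-2}}$, and so on. At time $\bar t=t_{k_1}+2\tau_{k_1}$ we obtain
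\[
\F_{\bar t}(K_0^{\mu_k})\supset(K_{\bar t})^{2\mu_{k_1}}\qquad\text{for all }k\ge k_1 .
\]
Letting $k\to\infty$, \eqref{outer} gives $K_{\bar t}\supset(K_{\bar t})^{2\mu_{k_1}}$. This is impossible, since $\bar t<T^*$.

So the process stops, and $Z'$ is covered by the sets $Z_k\setminus Z_{k+1}$, $k\ge k_1$, which have diameter at most $5\tau_k$. As $k_1$ is arbitrarily large, $\Ha^\alpha(Z')=0$ for all $\alpha>0$.

\medskip
\textbf{Step 2:} (\emph{Separation of nested flows.})

Fix $t_0\ge0$ and $\mu\in(0,1)$. Let $u$ be the solution of \eqref{level} which starts at time $t_0$ from $-\min\{\dist(\cdot,K_{t_0}),\mu\}$. Then $\{u(\cdot,t)\ge0\}=K_t$, and the open set $O_t=\{u(\cdot,t)>-\mu\}$ is contained in $\F_{t-t_0}((K_{t_0})^\mu)$. Let $W(t)=|O_t\setminus K_t|$. We claim that there is $c_R>0$ such that
\begin{equation}\label{separation}
\dist(K_T,O_T^c)\ge c_R\int_{t_0}^TW(t)\,dt\qquad\text{for all }T>t_0 .
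\end{equation}

The function $W$ is lower semicontinuous. So it is enough to prove that $\dist(K_t,O_t^c)\ge g(t)$ for every smooth $g$ with $g(t_0)=\mu/2$, $g'\le c_RW$, and $g\le0$ for large $t$. If this fails, then for every $\eta>0$ the function
\[
|x-y|-g(t)+\frac{(t-t')^2}{\eta},\qquad x\in K_t,\quad y\notin O_{t'},
\]
has a negative minimum, attained with $x,y\in B_R$. As $\eta\to0$ along a sequence, $t$ and $t'$ tend to a common limit $\bar t$. The Lipschitz bound for $u$ gives $\dist(K_t,O_t^c)\ge\mu$ at all times. Therefore $\bar t>t_0$, $W(\bar t)>0$, and $x\ne y$ for small $\eta$.

Apply \eqref{visc} at $(x,t)$ and at $(y,t')$, and add the two inequalities. Up to the constant $c_*$, which we absorb in $c_R$, this gives
\[
g'(t)\ge H^s_{K_t}(x)+H^s_{O_{t'}^c}(y).
\]
By minimality, the sets $K_t-x$ and $O_{t'}^c-y$ can meet only in a translate of a positive level set of $\dist(\cdot,K_t)$, which is a null set. Hence the right-hand side equals
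\[
2\int_{(O_{t'}-y)\setminus(K_t-x)}\frac{dz}{|z|^{m+s}} .
\]
The domain of integration lies in $B_{2R}$ and has volume $\int(\chi_{O_{t'}}-\chi_{K_t})\,dz$. Letting $\eta\to0$ and using Fatou's lemma, we get $g'(\bar t)\ge2c_RW(\bar t)$ for a suitable $c_R$. This contradiction proves \eqref{separation}.

\medskip
\textbf{Step 3:} (\emph{A smooth flow near a stable time.})

Let $k$ be large, write $\mu=\mu_k$ and $\tau=\tau_k$, and let $\bar t$ be $k$-stable. We use Step 2 with $t_0=\bar t-2\tau$ and $T=\bar t+2\tau$. Stability implies that $\dist(K_T,O_T^c)\le2\mu$. Hence
\begin{equation}\label{volume}
\int_{t_0}^TW(t)\,dt\le C\mu .
\end{equation}
Choose $t_1\in(t_0,\bar t-\tau)$ with $W(t_1)\le C\mu/\tau$. Let $\tilde u$ be the solution of \eqref{level} which starts at time $t_1$ from
\[
\tilde u_0=-\min\{\dist(\cdot,K_{t_1}),\mu\}.
\]
Since $u$ is $1$-Lipschitz, $\tilde u_0\le u(\cdot,t_1)$, and so $\tilde u\le u$. Thus $\tilde u=0$ on $K_t$ and $\tilde u=-\mu$ outside $O_t$. Moreover $\|\nabla\tilde u_0\|_{L^1}\le W(t_1)$, and therefore $[\tilde u_0]\le C\mu/\tau$.

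Let $E^\eps$ be the flows given by Proposition \ref{graphs} for $\tilde u_0$, with the Jacobi field $\phi\ge1$ from \eqref{field}. Take $\eps\ll\mu$ so small that $|\tilde u^\eps-\tilde u|<\mu/4$ on $B_{R+1}\times[t_1,T]$. In the region
\[
\Omega=\Big\{|x'|<R+1,\ \ -\frac{3\mu}{4\eps}<x_d<-\frac{\mu}{4\eps},\ \ t_1<t<T\Big\}
\]
we then have
\begin{equation}\label{sandwich}
K_t\times\R\subset E^\eps_t\subset O_t\times\R ,
\end{equation}
and the boundary of $E^\eps_t$ lies over $O_t\setminus K_t$. Since $\phi\,d\Ha^m=(1+\eps^{-2})^{1/2}dx'$, we deduce from \eqref{volume} and Proposition \ref{graphs} that
\[
\iint_\Omega(\phi+H^2)\le\frac{C\mu}{\eps\tau}.
\]
The region $\Omega$ contains at least $c\mu/\eps$ disjoint horizontal slabs of height $4$. In one of them the integral is at most $C/\tau$. After a vertical translation we may assume that this slab is $\{|x_d|<2\}$.

\medskip
\textbf{Step 4:} (\emph{Covering the singular set.})

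Let $\rho=\rho_k=\mu^{1/\bar d}$. Let $(x,t)\in\Sing\K$ with $|t-\bar t|\le\tau/4$, let $|z|\le1/2$, and put $X=(x,z,t)$. By \eqref{volume} and \eqref{sandwich}, the sets $E^\eps$ and $\K\times\R$ differ in $Q_\rho(X)$ by a space-time volume at most $C\mu\rho=C\rho^{\bar d+1}$. For large $k$, Lemma \ref{transfer}(b) therefore gives $b(X,\rho)\ge\eps_0/2$ for the flow $E^\eps$. By \eqref{taylor},
\begin{equation}\label{witness}
Q_\rho(X)\text{ contains a boundary point }Y\text{ of }E^\eps\text{ with }r(Y)\le C\rho .
\end{equation}

We cover $B_R\times[-1,1]\times[\bar t-\tau/2,\bar t+\tau/2]$ by $\tau^{-C}$ cylinders of radius $\tau/2$ centered in this set. The cylinders with doubled radius lie in the slab chosen in Step 3. After rescaling, Theorem \ref{apriori} applies in each of them with $\Lambda=\tau^{-C}$. Fix $\delta>0$. Since $\tau^{-C}\le\rho^{-\delta}$ for large $k$, the points $Y$ in \eqref{witness} are covered by $\rho^{-(m+1-s)-3\delta}$ cylinders of radius $C\rho$.

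Now \eqref{witness} holds for every height $|z|\le1/2$, so each singular point accounts for at least $c/\rho$ of these cylinders. It follows that $\Sing\K\cap\{|t-\bar t|\le\tau/4\}$ is covered by $C\rho^{-(m-s)-3\delta}$ cylinders of radius $C\rho$.

The $k$-stable times in a bounded interval $[a,b]\subset(0,T^*)$ are covered by $C(b)/\tau_k$ intervals of radius $\tau_k/4$ centered at $k$-stable times. Every time in $[a,b]\setminus Z$ is $k$-stable for infinitely many $k$. Hence the parabolic Hausdorff measure of dimension $m-s+4\delta$ of the singular points at these times is at most
\[
C(b)\lim_{k_1\to\infty}\sum_{k\ge k_1}\frac{\rho_k^{\delta}}{\tau_k}=0 .
\]
As $\delta$ is arbitrary, $\dim_P(\Sing\K\setminus(\R^m\times Z))\le m-s$.

\medskip
\textbf{Step 5:} (\emph{Flows of finite energy.})

Assume that $[\chi_{K_t}]\le\Lambda$ for all $t$, and let $\bar t>2\rho^{1+s}$. By Lemma \ref{transfer}(a), each $(x,t)\in\pa\K$ with $|t-\bar t|<\rho^{1+s}$ satisfies
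\[
\int_{t-\rho^{1+s}}^t\int_{B_\rho(x)\cap K_{t'}}\int_{B_\rho(x)\setminus K_{t'}}\frac{dy\,dz}{|y-z|^{m+s}}\,dt'\ge c\rho^{m-s}\rho^{1+s}.
\]
By bounded overlap, $\pa\K\cap\{|t-\bar t|<\rho^{1+s}\}$ is covered by $C\Lambda\rho^{-(m-s)}$ cylinders of radius $\rho$. We cover $Z$ by intervals of radii $\rho_i^{1+s}$ with $\sum_i\rho_i^\delta$ arbitrarily small, and the last claim follows.
\end{proof}

We now deduce the Main Theorem, recalling that $m-s=n+1-s$. Its first statement is contained in Theorem \ref{precise}.

Assume next that $|\{0<\dist(\cdot,K_0)<\mu\}|=O(\mu)$. Then $u_0=-\min\{\dist(\cdot,K_0),\mu\}$ satisfies $[u_0]=O(\mu)$. The corresponding solutions $u$ satisfy $u(\cdot,t)/\mu\to\chi_{K_t}-1$ pointwise as $\mu\to0$. By Proposition \ref{graphs} and Fatou's lemma, $[\chi_{K_t}]$ is bounded. So Theorem \ref{precise} gives $\dim_P\Sing\K\le n+1-s$.

For the statements on time slices, note that a cylinder of radius $\rho$ has duration $2\rho^{1+s}$. So if a set has zero parabolic Hausdorff measure of dimension $\alpha\ge1+s$, then almost every time slice has zero $\Ha^{\alpha-1-s}$-measure. This gives the bound $n-2s$. Likewise, the projection of the set on the time axis has dimension at most $\alpha/(1+s)$, for any $\alpha>0$. For $n=1$ this gives the bound $(2-s)/(1+s)$ on the singular times. They form a closed subset of $(0,\infty)$ because $\Sing\K$ is relatively closed and bounded in space. At any other time $\pa K_t$ is a compact smooth embedded one-dimensional manifold. This completes the proof. \qed

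\begin{remark}\label{shell}
Let $K_0=\{1\le|x|\le1+h\}$ with $h$ small. Comparison with shrinking balls shows that $K_t\subset\{||x|-1|\le Ch\}$ for $t\le h$. By Lemma \ref{transfer}(a) with $\rho^{1+s}=h/2$, the set $K_h$ is empty. At the extinction time the set is nonempty and rotationally symmetric, so it contains a sphere of radius close to $1$. All points of this sphere are singular. Hence $\dim_P\Sing\K\ge n$ for this smooth initial set.
\end{remark}

\appendix
\section{}

We prove Theorem \ref{schauder}. For a measurable function $a(x,z,t)$ which is even in $z$, let $\|a\|_\gamma=\sup_{z,t}\|a(\cdot,z,t)\|_{C^\gamma(\R^m)}$. We use the following result of Mikulevi\v cius and Pragarauskas \cite{MP}.

\begin{theorem}\label{linear}
Let $\gamma\in(0,1)$ with $\gamma+s\neq1$. Then $\|\mathcal L_aw\|_{C^\gamma}\le C\|a\|_\gamma\|w\|_{C^{1+s+\gamma}}$. If moreover $a\ge\lambda>0$ and $\|a\|_\gamma\le1/\lambda$, then for $T\le1$ and $f\in L^\infty(0,T;C^\gamma)$ the problem
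\[
\pa_tw=\mathcal L_aw+f,\qquad w(\cdot,0)=0,
\]
has a unique solution in $L^\infty(0,T;C^{1+s+\gamma})$, and $\sup_t\|w\|_{C^{1+s+\gamma}}\le C(\gamma,\lambda)\sup_t\|f\|_{C^\gamma}$.
\end{theorem}

By difference quotients and the Leibniz rule, the theorem extends to all $\gamma>0$ such that $\gamma$ and $\gamma+s$ are not integers. Fix $\alpha\in(0,1-s)$ such that $\alpha+js$ is never an integer. The coefficient $a[v]$ is even in $z$ and bounded below in terms of $\|\nabla v\|_\infty$. The map $v\mapsto a[v]$ is Lipschitz on bounded subsets of $C^{1+\gamma}$, with values in the norm $\|\cdot\|_\gamma$.

\begin{proof}[\textbf{Proof of Theorem \ref{schauder}}]
\textbf{Claim (a):} Given $\bar v$ with $\sup_t\|\bar v-v_0\|_{C^{1+\alpha}}\le1$, let $v$ solve $\pa_tv=\mathcal L_{a[\bar v]}v$ with initial value $v_0$. Theorem \ref{linear} bounds $v$ in $C^{1+s+\alpha}$ and $\pa_tv$ in $C^\alpha$, in terms of $\|v_0\|_{C^2}$. By interpolation, $\|v-v_0\|_{C^{1+\alpha}}\le CT^{s/(1+s)}$. The same argument applied to a difference of two solutions gives
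\[
\sup_t\|v_1-v_2\|_{C^{1+\alpha}}\le CT^{s/(1+s)}\sup_t\|\bar v_1-\bar v_2\|_{C^{1+\alpha}} .
\]
So for small $T$ there is a fixed point. Applying Theorem \ref{linear} with $\gamma=\alpha+js$ for $j=1,2,\dots$ bounds all its space derivatives. The equation then bounds the time derivatives.

\textbf{Claim (b):} We first prove a conditional estimate. Suppose that the flow coincides with the subgraph of $v$ in $\{|x'|<1,\ |x_d|<\Lambda+1\}\times[-1,0]$, and that $\|v(\cdot,t)\|_{C^2}\le\Lambda$. We claim that
\begin{equation}\label{conditional}
|\nabla^kv|+|\pa_t\nabla^kv|\le C(k,\Lambda)\qquad\text{for }|x'|\le1/2,\ t\in[-1/2,0].
\end{equation}

Assume that $v$ is bounded in $C^{1+\gamma}$ on some cylinder. Let $\xi(x',t)$ be a cut-off function vanishing near the parabolic boundary of that cylinder. Let $\tilde v$ be the product of $v$ with a second, spatial cut-off function, equal to $1$ near the support of $\xi$. The subgraph of $\tilde v$ differs from $E_t$ only at a fixed distance from the part of the graph over this support. There
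\[
\pa_t\tilde v=\mathcal L_a\tilde v+\sqrt{1+|\nabla v|^2}\,f(x',v,t),\qquad a=a[\tilde v],
\]
where all space derivatives of $f$ are bounded. Moreover
\[
\mathcal L_a(\xi\tilde v)-\xi\mathcal L_a\tilde v=\tilde v\,\mathcal L_a\xi+2\int\frac{(\xi(x'+z)-\xi(x'))(\tilde v(x'+z)-\tilde v(x'))}{|z|^{m+1+s}}\,a\,dz
\]
is bounded in $C^\gamma$ in terms of $\|\tilde v\|_{C^{1+\gamma}}$. So Theorem \ref{linear} bounds $\xi\tilde v$ in $C^{1+s+\gamma}$. Iterating from $\gamma=\alpha$ on shrinking cylinders proves \eqref{conditional}.

It remains to obtain an interior bound for $\nabla^2v$ under the assumptions of (b). Choose $X=(x',t)$ maximizing
\[
\min\{1-|x'|,(1+t)^{1/(1+s)}\}\,|\nabla^2v(x',t)| .
\]
Suppose that the maximum is very large. Center the flow at the point of the graph over $X$, and rescale so that $|\nabla^2v|=1$ there. Then $|\nabla^2v|\le2$ and $|\nabla v|\le L_0$ for $|x'|<1$ and $t\in[-1,0]$, and $|v|\le C$ by \eqref{ball}. By \eqref{conditional} we have $|\nabla^3v|\le C$ near the center. Interpolation gives $1\le CL_0^{1/2}$, which is false for small $L_0$. Hence the maximum is bounded by a constant, and \eqref{conditional} gives the claim after a rescaling and a covering.
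\end{proof}

\end{document}
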